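\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\rr{\mathbb R}
\def\cc{\mathbb C}
\def\zz{\mathbb Z}
\def\rp{\mathbb{RP}}
\def\mcb{\mathcal B}
\def\mcc{\mathcal C}
\def\var{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\def\id{\operatorname{id}}
\def\im{\operatorname{Im}}

\title{Planar projective billiards filled by caustics are conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a projective billiard the mirror law at each boundary point is replaced by an arbitrary projective involution of the lines through that point that fixes the tangent line. Tabachnikov's generalization of the Birkhoff Conjecture predicts that if closed caustics foliate a collar of the boundary, then the boundary and the caustics are conics whose duals form a pencil. Glutsyuk proved this in the presence of a rational first integral. We prove it for every continuous foliation by convex caustics that fills a dense part of the table. The boundary is $C^3$ with positive curvature, and no regularity of the reflection law is assumed. We obtain the same conclusion for $C^2$ reflection laws when the foliation merely passes rotation number $1/3$, in each of three cases: the billiard preserves an area form; the foliation is analytic and obeys Poncelet's closure theorem; the boundary is a conic. The case of an arbitrarily thin collar is not settled here.
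\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results: rigidity of integrable dual billiards}

The closed caustics of an elliptic billiard are the confocal ellipses. They fill the whole table except for the segment joining the foci. The Birkhoff Conjecture says that no other convex table has a continuous family of closed caustics next to its boundary. S.~Tabachnikov \cite{tab08} conjectured that this rigidity survives when the mirror law is replaced by an arbitrary projective reflection law. This adds a second unknown function to the problem, and it takes away both the variational principle and the invariant area.

We begin with the dual form of his conjecture, using the terminology of \cite{gl}. An \emph{oval} is a closed embedded $C^3$-smooth curve with nowhere zero curvature in an affine chart of $\rp^2$. A \emph{convex curve} is the boundary of a bounded convex open subset of some affine chart; it need not be smooth. The projective tangent line to an oval at a point $P$ is denoted by $L_P$.

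\begin{definition}
A \emph{dual billiard} on an oval $\gamma$ assigns to each $P\in\gamma$ a non-trivial projective involution $\sigma_P$ of $L_P$ that fixes $P$. It is \emph{$C^2$-smooth} if the second fixed point of $\sigma_P$ is a $C^2$ function of $P$. An \emph{invariant curve} is a convex curve $\Gamma$, with $\gamma$ strictly inside it, such that every $\sigma_P$ interchanges the two points of $L_P\cap\Gamma$.
\end{definition}

\begin{definition}
A dual billiard is \emph{integrable} if an annulus adjacent to $\gamma$ from the outside carries a $C^0$-foliation by closed curves $\Gamma_t$, $0\le t<1$, where $\Gamma_0=\gamma$ and the other leaves are invariant curves.
\end{definition}

\begin{example}
Let $\gamma$ belong to a pencil of conics without real base points. By Desargues' theorem, the conics of the pencil cut each line $L_P$ in the orbits of a projective involution. The resulting dual billiard is integrable. It is said to be \emph{of pencil type}.
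\end{example}

\begin{conjecture}[Tabachnikov \cite{tab08}]\label{conj}
In every integrable dual billiard the curve $\gamma$ and the other leaves are conics of one pencil.
\end{conjecture}

A.~Glutsyuk \cite{gl} proved the conjecture for $C^4$-smooth curves when the foliation has a rational first integral. We impose no algebraic condition. Instead, we ask the foliation to extend far enough from $\gamma$.

\begin{definition}
The foliation is \emph{complete} if the lines that meet at least one leaf are dense in the space of all lines.
\end{definition}

For instance, the foliation dual to the full family of confocal elliptic caustics is complete. Our first main result has no further hypotheses. In particular, the involutions are not assumed to depend continuously on $P$.

\begin{theorem}\label{tcomplete}
Let a dual billiard on an oval $\gamma$ be integrable with a complete foliation. Then $\gamma$ and all the other leaves are conics of one pencil.
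\end{theorem}

The second result needs a much smaller foliated region. Orient $\gamma$. From a point $A$ of a leaf $\Gamma\neq\gamma$ issue two chords of $\Gamma$ tangent to $\gamma$. Exactly one of them agrees with the orientation of $\gamma$ at its tangency point $P$. The \emph{dual billiard map} is $T(A)=\sigma_P(A)$. It acts on each leaf as a circle homeomorphism, so each leaf has a rotation number. This number tends to zero as the leaf tends to $\gamma$.

\begin{definition}
The foliation is \emph{wide} if some leaf has rotation number greater than $1/3$. It has the \emph{Poncelet property} if every leaf that contains a periodic point of $T$ consists of periodic points. It is \emph{analytic} if its leaves, including $\gamma$, are level curves of a real analytic function without critical points defined on a neighborhood of the annulus.
\end{definition}

\begin{theorem}\label{twide}
Let a $C^2$-smooth dual billiard on an oval $\gamma$ be integrable with a wide foliation. Assume one of the following:
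\begin{itemize}
\item[(a)] $T$ preserves an area form whose density is positive and locally Lipschitz on the foliated annulus, $\gamma$ included;
\item[(b)] the foliation is analytic and has the Poncelet property;
\item[(c)] $\gamma$ is a conic.
\end{itemize}
Then the dual billiard is of pencil type, and every invariant curve is a conic of that pencil.
\end{theorem}

Case (b) is a converse to Poncelet's closure theorem. Case (c) says that, among all the reflection laws on a conic, only those defined by pencils have wide foliations.

\begin{remark}
We do not prove Conjecture \ref{conj} for thin annuli. Nor do we remove the assumptions (a)--(c) from Theorem \ref{twide}, and no first-order argument can do so. Indeed, let $F=|z|^2+\var\operatorname{Re}z^3$ on $\rr^2=\cc$, and let $\gamma$ be the oval of $\{F=1\}$. In an affine coordinate $u$ on $L_P$ centered at $P$ one has $F=1+c_2u^2+c_3u^3$ with $c_3=O(\var)$. The projective involutions $u\mapsto-u/(1-c_3u/c_2)$ preserve $F$ up to $O(\var^2)$ on any bounded set. Yet the distance from $\gamma$ to the nearest conic is of order $\var$.
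\end{remark}

\subsection{Projective billiards}

\begin{definition}[\cite{tabpr}]
A \emph{projective billiard} is an oval $C$ with a field $\mathcal N$ of transversal lines. The reflection at $Q\in C$ is the projective involution of the lines through $Q$ whose fixed lines are $L_Q$ and $\mathcal N(Q)$. A \emph{caustic} is a convex curve inside $C$ such that for every $Q\in C$ the reflection interchanges its two support lines through $Q$.
\end{definition}

Projective duality takes ovals to ovals, projective billiards to dual billiards, and caustics to invariant curves. A point of the table lies on some leaf of a foliation by caustics exactly when its dual line meets some leaf of the dual foliation. Thus Theorem \ref{tcomplete} is equivalent to the following statement.

\begin{theorem}
Let an oval $C$ carry an arbitrary transversal line field. Suppose that $C$ and a family of caustics form a $C^0$-foliation of an annulus that is dense in the table. Then $C$ and these caustics are conics, and their dual conics belong to one pencil.
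\end{theorem}

Theorem \ref{twide} translates in the same way. Its assumption (a) holds for all the classical reflection laws, which gives the next special case.

\begin{corollary}\label{cclass}
Consider the usual billiard inside an oval in the Euclidean plane, the hyperbolic plane or an open hemisphere, or the outer billiard about an oval in the affine plane. If its caustics (respectively, invariant curves) form a wide foliation, then the oval is a conic.
\end{corollary}

\subsection{Sketch of proof and plan of the paper}

In Section 2 we describe a point outside $\gamma$ by the parameters $a<b$ of the two tangent lines through it. We also find a leaf that consists of $3$-periodic points. The annulus between $\gamma$ and this leaf becomes a band $\mcb$ in the $(a,b)$-plane.

Step 1 (Section 3). The foliation forces the inequality
$$\iint_\mcb\pa_a\Delta\,\pa_b\Delta\,da\,db\le0$$
for sufficiently regular coboundaries $\Delta$ of $T$ that vanish on $\pa\mcb$. No invariant measure is used here.

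Step 2 (Section 4). Under assumption (a), the logarithmic Jacobian of $T$ is a coboundary. In suitable coordinates it equals a function $E(a,b)$ that depends on $\gamma$ alone, and that vanishes identically only for conics. Two facts drive the proof. First, $E\,\pa_a\pa_bE\le0$ at every point. Second, on a leaf of $3$-periodic points the boundary term that arises in Step 1 has a pointwise sign too. Together they reverse the inequality of Step 1, so $\gamma$ is a conic.

Step 3 (Section 5). On a conic we construct a second coboundary with the same two sign properties. Its vanishing gives a quadratic first integral. This proves cases (a) and (c) of Theorem \ref{twide}.

Step 4 (Section 6). In case (b) we construct an invariant area form by continuing the leaves to complex values of their parameter.

Step 5 (Section 7). A complete foliation converges to a pair of lines, possibly coincident. This pair determines all the involutions and yields an invariant area form. Theorem \ref{tcomplete} then follows from case (a).

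\subsection{Historical remarks}

The Birkhoff Conjecture first appeared in print in \cite{por}. M.~Bialy brought E.~Hopf's integral-geometric method to billiards. He showed that only disks have a fully foliated phase cylinder \cite{b93,b13}, and that only ellipses have fully foliated outer billiards \cite{b24}. Bialy and Mironov \cite{bm} proved the conjecture for centrally symmetric Euclidean tables foliated up to a curve of $4$-periodic points. Step 1 is a form of Hopf's method, close in spirit to the energy identities of integral geometry \cite{psu}. The idea of stopping the integration at a periodic curve comes from \cite{bm}.

N.~Innami \cite{inn} proved that a Euclidean table with convex caustics of rotation numbers tending to $1/2$ is an ellipse. Step 5 uses the passage to a degenerate caustic from the proof of this theorem by Arnold and Bialy \cite{ab}. For projective billiards the degenerate caustic determines only the reflection law and puts no restriction on the curve. When it is a point, the dual billiard is an outer billiard, and one arrives at the situation of \cite{b24}.

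For Euclidean tables, perturbative rigidity was proved in \cite{ks,kkz}. The recent preprints \cite{oai} give a proof of the conjecture for $C^\infty$ Euclidean tables with arbitrarily thin collars. They do not treat other reflection laws, and we do not use their results. To our knowledge, the earlier results on general dual billiards all have algebraic hypotheses: a rational integral \cite{gl,glmulti}, or complex algebraic caustics \cite{gl,glcaust}. They grew out of the work on polynomial integrals; see \cite{tab08,gs,gljems} and the references there.

\section{Preliminaries}

\subsection{Coordinates on the phase cylinder}

Choose a $1$-periodic $C^3$ lift $\gamma:\rr\to\rr^3$ of the oval such that
$$w:=\det(\gamma,\gamma',\gamma'')>0.$$
A counterclockwise parametrization in the plane $x_3=1$ is one such lift. We write $L_x$ for the tangent line at $\gamma(x)$, and we set
$$\ell=\gamma\times\gamma',\qquad K(a,b)=\ell(a)\cdot\gamma(b),\qquad \delta=b-a.$$
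By convexity, $K(a,b)>0$ for $\delta\notin\zz$, and $\det(\gamma(a),\gamma(b),\gamma(c))>0$ for $a<b<c<a+1$. The symbols $\pa_1,\pa_2$ denote the derivatives in the first and second arguments. Put
$$y(a,b)=\pa_2\log K(a,b),\qquad W(a,b)=\pa_1\pa_2\log K(a,b).$$
We have $\ell\times\ell'=w\gamma$. Together with Lagrange's identity
\begin{equation}\label{lagr}
(u_1\cdot u_3)(u_2\cdot u_4)-(u_1\cdot u_4)(u_2\cdot u_3)=(u_1\times u_2)\cdot(u_3\times u_4),
\end{equation}
this gives
\begin{equation}\label{W}
W(a,b)=\frac{w(a)K(b,a)}{K(a,b)^2}>0.
\end{equation}
Taylor's formula yields
$$K=\delta^2\int_0^1(1-\theta)\,\ell(a)\cdot\gamma''(a+\theta\delta)\,d\theta,\qquad
\pa_2K=\delta\int_0^1\ell(a)\cdot\gamma''(a+\theta\delta)\,d\theta.$$
Consequently,
\begin{equation}\label{diag}
\delta\,y(a,b)\ \text{ and }\ \delta^2W(a,b)\ \text{ are $C^1$ across the diagonal and equal $2$ on it.}
\end{equation}

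The points of $L_x$ other than the tangency point are $[\gamma'(x)-y\gamma(x)]$, $y\in\rr$. In the coordinate $y$ the involution of $L_x$ has the form
$$y\mapsto2s(x)-y$$
with a $1$-periodic function $s$. The dual billiard is $C^2$-smooth exactly when $s\in C^2$. The point $L_a\cap L_b$ is represented by the vector
\begin{align}
A(a,b)=\ell(a)\times\ell(b)&=K(b,a)\big(\gamma'(a)-y(b,a)\gamma(a)\big)\notag\\
&=K(a,b)\big(y(a,b)\gamma(b)-\gamma'(b)\big).\label{A}
\end{align}
We also note that
\begin{equation}\label{jac}
|\det(Z,\pa_xZ,\pa_yZ)|=w(x)\quad\text{for }Z=\gamma'(x)-y\gamma(x).
\end{equation}
By (\ref{W}) and (\ref{jac}), the map $(a,b)\mapsto[A(a,b)]$ is a local diffeomorphism off the diagonal.

The \emph{phase cylinder} $M$ is the strip $a<b<a+1$ modulo the shift by $(1,1)$. Let $s\in C^2$, and define
$$v_+(a,b)=y(a,b)-s(b),\qquad v_-(a,b)=s(a)-y(b,a),$$
$$\pi_+(a,b)=(b,v_+),\qquad \pi_-(a,b)=(a,v_-).$$
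Then
\begin{equation}\label{twist}
\pa_1v_+(a,b)=W(a,b),\qquad \pa_2v_-(a,b)=-W(b,a).
\end{equation}
By (\ref{W}), (\ref{diag}) and periodicity, $\pi_+$ and $\pi_-$ are diffeomorphisms of $M$ onto the cylinder $(\rr/\zz)\times\rr$, whose coordinates we denote by $(x,v)$. The absolute values of their Jacobians are $W(a,b)$ and $W(b,a)$. The diagonal corresponds to $v=+\infty$. The dual billiard map sends $(a,b)$ to the point $(b,c)$ with $v_-(b,c)=v_+(a,b)$. In other words,
$$T=\pi_-^{-1}\circ\pi_+.$$

\subsection{Invariant curves and their slopes}

Let $\Gamma$ be an invariant curve. Let $\mcc\subset\rr^3$ be the open convex cone over its interior that contains the lift $\gamma$. The plane spanned by $\gamma(x),\gamma'(x)$ meets $\mcc$ in an angle smaller than $\pi$ that contains $\gamma(x)$. By invariance, there is a number $V(x)>0$ such that
\begin{equation}\label{cone}
\gamma'-y\gamma\in\mcc\iff y<s-V,\qquad y\gamma-\gamma'\in\mcc\iff y>s+V.
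\end{equation}
This needs no regularity of $s$. The functions $s\pm V$ are continuous by convexity, and hence so is $V$.

From here to the end of Section 6 the dual billiard is $C^2$-smooth. By (\ref{A}) and (\ref{cone}),
\begin{equation}\label{graph}
A(a,b)\in\pa\mcc\iff v_-(a,b)=V(a)\iff v_+(a,b)=V(b).
\end{equation}
The set (\ref{graph}) is therefore a continuous graph over both $a$ and $b$. It is the graph $b=f(a)$ of an increasing homeomorphism of $\rr$ with $f(a+1)=f(a)+1$. This is the lift of $T|_\Gamma$ that defines the rotation number. The open annulus between $\gamma$ and $\Gamma$ is identified with the band
$$\mcb=\{a<b<f(a)\}\subset M,\qquad\text{and}\qquad \pi_+(\mcb)=\pi_-(\mcb)=\{v>V(x)\}.$$
By $\overline\mcb$ we mean the closed band $a\le b\le f(a)$, diagonal included.

\begin{proposition}\label{pslope}
The functions $f$ and $V$ have right derivatives $\mu$ and $V'$ everywhere, and $0<\mu<\infty$. For $b=f(a)$ and $c=f(b)$,
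\begin{equation}\label{slope}
\pa_2v_+(a,b)<V'(b)<\pa_1v_-(b,c).
\end{equation}
The functions $V$, $f$ and $f^{-1}$ are Lipschitz.
\end{proposition}

\begin{proof}
A convex curve has one-sided tangents at every point, and they are support lines. The coordinate lines $L_a$, $L_b$ enter the interior of $\Gamma$, so they are not support lines. Hence $\mu$ exists, and it is positive and finite. Differentiating (\ref{graph}) from the right gives
$$V'(b)=\pa_2v_+(a,b)+\frac{W(a,b)}{\mu(a)}=\pa_1v_-(b,c)-W(c,b)\mu(b).$$
This proves (\ref{slope}) and shows that $V'$, $\mu$ and $1/\mu$ are bounded. A continuous function with bounded right derivative is Lipschitz.
\end{proof}

For a foliation $\Gamma_t$ we write $\mcc_t$, $V_t$, $f_t$. The leaves are nested, disjoint, and leave no gaps. So $V_t$ strictly decreases and $f_t$ strictly increases with $t$, both are continuous in $(x,t)$, and $f_t\to\id$ as $t\to0$.

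\subsection{A leaf of triangles}

We call a leaf a \emph{leaf of triangles} if $f^3=\id+1$. The argument for the next lemma is standard for area-preserving twist maps.

\begin{lemma}\label{ltri}
Let the foliation be wide, and let $T$ preserve a measure with positive continuous density on the open foliated annulus. Then there is a leaf of triangles.
\end{lemma}

\begin{proof}
The rotation number of $f_t$ is continuous and non-decreasing in $t$. It equals $1/3$ on a non-empty compact interval $J\subset(0,1)$.

Suppose that $J$ is not a point. The corresponding leaves fill a compact invariant annulus, in which recurrent points are dense by Poincar\'e's theorem. A recurrent point of a circle homeomorphism with rotation number $1/3$ is $3$-periodic. Thus $f_t^3=\id+1$ for all $t\in J$, which contradicts strict monotonicity in $t$.

So $J=\{t_0\}$. We have $f_t^3<\id+1$ for $t<t_0$ and $f_t^3>\id+1$ for $t>t_0$. By continuity, $f_{t_0}^3=\id+1$.
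\end{proof}

\subsection{Symmetric kernels}

The next lemma will detect both the conic and the pencil. It is related to the characterization of conics by the Joachimsthal integral \cite{at}.

\begin{lemma}\label{lsym}
Let $n:\rr\to\rr^3$ satisfy $n(a)\cdot\gamma(b)=n(b)\cdot\gamma(a)$ whenever $|b-a|$ is small enough. Then $n=B\gamma$ for a constant symmetric matrix $B$.
\end{lemma}

\begin{proof}
Take three distinct points $b_1,b_2,b_3$ in a short interval. The vectors $\gamma(b_i)$ form a basis. On this interval the equations $n(a)\cdot\gamma(b_i)=n(b_i)\cdot\gamma(a)$ express $n(a)$ as $B\gamma(a)$. Every arc of $\gamma$ spans $\rr^3$. Hence $B$ is symmetric, and overlapping intervals give the same $B$.
\end{proof}

\section{An integral inequality for coboundaries}

Fix a leaf $\Gamma$ of the foliation, with its functions $f$, $V$ and its band $\mcb$. For a function $G$ on $\{v\ge V(x)\}$ put $G_\pm=G\circ\pi_\pm$. Then $G_+=G_-\circ T$, so $G_+-G_-$ is a coboundary. All the double integrals are taken over one period.

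\begin{definition}
A locally Lipschitz function $G$ on $\{v\ge V(x)\}$ is \emph{admissible} if
\begin{itemize}
\item[(i)] $G_-\to+\infty$ uniformly as $\delta\to0$, and $|\nabla G_-|\le CG_-/\delta$ almost everywhere near the diagonal;
\item[(ii)] $G_+-G_-$ extends to a Lipschitz function on $\overline\mcb$ that vanishes on the diagonal.
\end{itemize}
\end{definition}

\begin{proposition}\label{phopf}
Let $G$ be admissible, and let $\Delta=G_+-G_-$ vanish on the graph of $f$. Then
$$\iint_\mcb\pa_1\Delta\,\pa_2\Delta\,da\,db\le0.$$
\end{proposition}

\begin{proof}
We first replace condition (i) by the assumption that $G$ is constant for large $v$.

Through each point of $\{v>V(x)\}$ passes the graph of one function $V_t$. Its right slope at that point is a Borel function of the point, being a limit of continuous difference quotients. It is bounded on bounded sets by (\ref{slope}). Let $k=G_x+V_t'G_v$ be the derivative of $G$ along this graph, defined almost everywhere. Put $k_\pm=k\circ\pi_\pm$, and regard $\mu=f_t'(a)$ as a function on $\mcb$. By (\ref{twist}),
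$$P:=\pa_1G_+=W(a,b)\,G_v\circ\pi_+,\qquad Q:=\pa_2G_-=-W(b,a)\,G_v\circ\pi_-.$$
The function $kG_v$ is bounded and vanishes for large $v$. Computing its integral over $\{v>V(x)\}$ once by the substitution $\pi_+$ and once by $\pi_-$, we get
\begin{equation}\label{cancel}
\iint_\mcb(k_+P+k_-Q)\,da\,db=0.
\end{equation}
The chain rule along the leaves gives
$$k_+=\frac P\mu+\pa_2G_+=\frac P\mu+Q+\pa_2\Delta,\qquad k_-=\pa_1G_-+\mu Q=P-\pa_1\Delta+\mu Q.$$
Therefore
$$k_+P+k_-Q=\frac{(P+\mu Q)^2}{\mu}+\pa_1\Delta\,\pa_2\Delta+\big(\pa_1G_-\,\pa_2\Delta-\pa_2G_-\,\pa_1\Delta\big).$$
The last bracket is the Jacobian of two Lipschitz functions, one of which vanishes on $\pa\mcb$. Its integral is zero by Stokes' formula. Since $\mu>0$, equation (\ref{cancel}) gives the required inequality.

Now let $G$ be admissible. Take a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\Phi_R$ be a primitive of $\chi(\cdot/R)$. The first part of the proof applies to $\Phi_R\circ G$. Its coboundary is
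$$\Delta_R=\chi_R\Delta,\qquad \chi_R=\int_0^1\chi\Big(\frac{G_-+\theta\Delta}{R}\Big)d\theta.$$
The gradient of $\chi_R$ is supported where $R-C\le G_-\le2R+C$. So $|\nabla\chi_R|\le C/\delta$ by (i), uniformly for large $R$. By (ii), $|\Delta|\le C\delta$. Hence the gradients of $\Delta_R$ are uniformly bounded. Moreover, $\Delta_R=\Delta$ outside a neighborhood of the diagonal that shrinks as $R\to\infty$. Dominated convergence completes the proof.
\end{proof}

We will apply the inequality in the following form.

\begin{corollary}\label{ckey}
Let $G$ be admissible. Let $E=G_+-G_-$ be $C^1$ on $\overline\mcb$, with a continuous mixed derivative $\pa_1\pa_2E$ off the diagonal. Let $m$ be a periodic Lipschitz function such that
\begin{equation}\label{gauge}
m(f(x))-m(x)=E(x,f(x)),
\end{equation}
and set
$$\beta(x)=\pa_2E(f^{-1}(x),x)+\pa_1E(x,f(x)).$$
If $E\,\pa_1\pa_2E\le0$ on $\mcb$ and $m\beta\le0$ on $\rr$, then $E\,\pa_1\pa_2E\equiv0$ on $\mcb$.
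\end{corollary}

\begin{proof}
The function $G(x,v)-m(x)$ is admissible. Its coboundary $\Delta=E-m(b)+m(a)$ vanishes on both boundary components of $\mcb$. Let $\mcb_\var=\mcb\cap\{\delta>\var\}$. Integration by parts in $a$ gives
$$\iint_{\mcb_\var}\pa_1\Delta\,\pa_2\Delta=-\iint_{\mcb_\var}E\,\pa_1\pa_2E+\iint_{\mcb_\var}\big(m(b)-m(a)\big)\pa_1\pa_2E+O(\var).$$
In the last integral, integrate the term with $m(b)$ first in $a$, and the term with $m(a)$ first in $b$. The result is
$$\int_0^1m(x)\big(\pa_2E(x-\var,x)+\pa_1E(x,x+\var)-\beta(x)\big)\,dx.$$
As $\var\to0$, the sum of the first two terms in the bracket tends uniformly to $\frac d{dx}E(x,x)=0$. Thus
$$\iint_\mcb\pa_1\Delta\,\pa_2\Delta=\iint_\mcb|E\,\pa_1\pa_2E|+\int_0^1|m\beta|\,dx.$$
The left-hand side is non-positive by Proposition \ref{phopf}.
\end{proof}

\section{Invariant area forms: the underlying curve is a conic}

We use assumption (a) in the following form:
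\begin{equation}\label{area}
\begin{array}{c}
T\text{ preserves a measure }\omega=\delta\,\varrho(a,b)\,da\,db,\text{ where $\varrho$ is positive}\\
\text{and Lipschitz on the closed band of each leaf.}
\end{array}
\end{equation}
To see that (a) implies (\ref{area}), use (\ref{jac}) to write the spherical area on $\rp^2$ as
$$\frac{w(b)\,W(a,b)}{|y(a,b)\gamma(b)-\gamma'(b)|^3}\,da\,db.$$
By (\ref{diag}), this density is the product of $\delta$ and a function that is positive and $C^1$ up to the diagonal.

\begin{theorem}\label{tconic}
Let a $C^2$-smooth dual billiard have a wide foliation and satisfy (\ref{area}). Then $\gamma$ is a conic.
\end{theorem}

\begin{proof}
We work in the band of a leaf of triangles, which exists by Lemma \ref{ltri}. Since $\omega$ is invariant, its images under $\pi_+$ and $\pi_-$ coincide. Write the common image as $e^{-G}dx\,dv$. Then
$$G_+=\log\frac{W(a,b)}{\delta\varrho},\qquad G_-=\log\frac{W(b,a)}{\delta\varrho}.$$
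By (\ref{W}), the coboundary of $G$ equals
\begin{equation}\label{E1}
E(a,b)=\log\frac{W(a,b)}{W(b,a)}=\log\frac{w(a)}{w(b)}+3\log\frac{K(b,a)}{K(a,b)}.
\end{equation}
By (\ref{diag}), the function $G_-+3\log\delta$ is Lipschitz on $\overline\mcb$, while $E$ is $C^1$ on $\overline\mcb$ and vanishes on the diagonal. So $G$ is admissible. The last expression in (\ref{E1}) and the definition of $W$ give $\pa_1\pa_2E=3\big(W(b,a)-W(a,b)\big)$. Hence
\begin{equation}\label{sign1}
E\,\pa_1\pa_2E=-3\big(W(a,b)-W(b,a)\big)\log\frac{W(a,b)}{W(b,a)}\le0,
\end{equation}
with equality only where $E=0$.

We turn to the boundary term. Given $b$, let $a=f^{-1}(b)$ and $c=f(b)$, so that $f(c)=a+1$. Abbreviate $K(a,b)$ to $[ab]$, and similarly for the other pairs. A coboundary has zero sum along a periodic orbit. For (\ref{E1}) this means that
\begin{equation}\label{ceva}
[ab][bc][ca]=[ba][cb][ac].
\end{equation}
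Differentiating $E(a,b)+E(b,c)$ in $b$ with $a,c$ fixed gives $\beta(b)=3(X-Y)$, where
$$X=\frac{\pa}{\pa b}\log\frac{[ba]}{[bc]},\qquad Y=\frac\pa{\pa b}\log\frac{[ab]}{[cb]}.$$
Put $d=\det(\gamma(a),\gamma(b),\gamma(c))$ and $d^*=\det(\ell(a),\ell(b),\ell(c))$. By (\ref{lagr}),
$$X=\frac{w(b)\,d}{[ba][bc]},\qquad Y=\frac{d^*}{[ab][cb]}.$$
We have $X>0$ by convexity, and $Y=y(a,b)-y(c,b)=2V(b)>0$. Define
$$m(b)=\log\frac YX=\log\frac{d^*\,[ba][bc]}{d\,w(b)\,[ab][cb]}.$$
This function is periodic, and it is Lipschitz by Proposition \ref{pslope}. The determinants $d$ and $d^*$ do not change under cyclic permutations of the triangle. Using (\ref{ceva}), we obtain
$$e^{m(b)-m(a)}=\frac{w(a)}{w(b)}\,\frac{[ba]^2}{[ab]^2}\,\frac{[bc][ca]}{[cb][ac]}=\frac{w(a)}{w(b)}\,\frac{[ba]^3}{[ab]^3}=e^{E(a,b)}.$$
So $m$ satisfies (\ref{gauge}). Finally,
$$m\beta=-3(X-Y)\log\frac XY\le0.$$

Corollary \ref{ckey} and (\ref{sign1}) now give $E\equiv0$ on $\mcb$. By (\ref{E1}), the vector function $n=w^{-1/3}\ell$ satisfies the hypothesis of Lemma \ref{lsym}. So $n=B\gamma$ with $B$ symmetric and non-zero. Since $\ell\cdot\gamma=0$, we get $B\gamma\cdot\gamma\equiv0$. Thus $\gamma$ is a conic.
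\end{proof}

\section{Dual billiards on a conic. Proof of Theorem \ref{twide} in cases (a) and (c)}

By Theorem \ref{tconic}, it suffices to treat case (c). Throughout this section $\gamma$ is a conic carrying a $C^2$-smooth dual billiard with a wide foliation.

\subsection{Reduction to Hill's equation}

Identify $\rr^3$ with the symmetric square of $\rr^2$ in such a way that $\gamma(x)=e(x)^2$, where $e(x)=(\cos\pi x,\sin\pi x)$. The line $L_a$ consists of the products divisible by $e(a)$, so $L_a\cap L_b=[e(a)e(b)]$. Up to a constant factor,
\begin{equation}\label{Kconic}
K(a,b)=\det(e(a),e'(a))\,D(a,b)^2,\qquad D(a,b):=\det(e(a),e(b)).
\end{equation}
In particular, $K$ and $W$ are symmetric. By (\ref{twist}), $T$ preserves $W\,da\,db$. Lemma \ref{ltri} provides a leaf of triangles, and we let $f,V,\mcb$ refer to it.

Along the graph of $f$, which is Lipschitz, the symmetry of $K$ and (\ref{graph}) give
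$$d\log K=\big(s(a)-V(a)\big)da+\big(s(b)+V(b)\big)db.$$
Integrating over a period, we find $\int_0^1s\,dx=0$.

We may therefore multiply $e$ by the positive periodic function $\la$ defined by $\la^2=c\exp(-\int_0^x s)$. For the new lift, the second fixed point of the involution is $[\gamma']$. Next we take $\int_0^x\pi\la^2$ as the new parameter, choosing the constant $c$ so that the period remains $1$. After these changes $e\in C^3$, formula (\ref{Kconic}) still holds, and
$$s\equiv0,\qquad\det(e,e')\equiv1,\qquad e(x+1)=-e(x).$$
Hence $e''=-pe$ with a periodic function $p\in C^1$. Set
$$\xi=\frac{v_+}2=\frac{\pa_2D}D,\qquad \eta=\frac{v_-}2=-\frac{\pa_1D}D,\qquad U=\frac1{D^2}.$$
Hill's equation and the Pl\"ucker relation $D\,\pa_1\pa_2D-\pa_1D\,\pa_2D=1$ give
\begin{equation}\label{ric}
\begin{aligned}
\pa_1\xi&=U,&\pa_2\xi&=-p(b)-\xi^2,&\pa_1U&=2\eta U,\\
\pa_2\eta&=-U,&\pa_1\eta&=p(a)+\eta^2,&\pa_2U&=-2\xi U.
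\end{aligned}
\end{equation}

\subsection{The quadratic integral}

Consider the function
$$G(x,v)=\frac{v^2}4+\frac{p(x)}3\qquad\text{and its coboundary}\qquad E=\xi^2-\eta^2+\frac{p(b)-p(a)}3.$$

\begin{proposition}\label{pint}
One has $E\equiv0$ on $\mcb$.
\end{proposition}

\begin{proof}
We check the hypotheses of Corollary \ref{ckey}. Hill's equation gives
$$D=\delta-\int_a^b(b-x)p(x)D(a,x)\,dx,\qquad \pa_2D=1-\int_a^bp(x)D(a,x)\,dx.$$
So $(D-\delta)/\delta^3$ and $(\pa_2D-1)/\delta^2$ are $C^1$ across the diagonal, where they equal $-p/6$ and $-p/2$. It follows that $\xi^2-\delta^{-2}$ is $C^1$ on $\overline\mcb$ and equals $-2p/3$ on the diagonal. By symmetry, the same holds for $\eta^2-\delta^{-2}$. Hence $G$ is admissible and $E\in C^1(\overline\mcb)$.

By (\ref{ric}),
$$\pa_1\pa_2(\xi^2)=-2U\big(3\xi^2+p(b)\big),\qquad \pa_1\pa_2(\eta^2)=-2U\big(3\eta^2+p(a)\big).$$
Therefore
\begin{equation}\label{sign2}
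E\,\pa_1\pa_2E=-6UE^2\le0.
\end{equation}

Now take a triangle $a=f^{-1}(b)$, $b$, $c=f(b)$, and write $z_x=V(x)/2$. Then $\xi(a,b)=\eta(b,c)=z_b$. Adding these two expressions and using the Pl\"ucker relation, we get
$$2z_b=\frac{D(a,c)}{D(a,b)D(b,c)}.$$
The same formula holds at the other two vertices, and $D(c,a+1)=D(a,c)$. Multiplying the formulas in pairs gives
$$U(a,b)=4z_az_b,\qquad U(b,c)=4z_bz_c.$$
In the expression for $\beta$ the terms with $p'$ cancel. By (\ref{ric}),
\begin{align*}
\beta(b)&=-4z_b\big(p(b)+z_b^2\big)+2z_aU(a,b)+2z_cU(b,c)\\
&=-4z_b\big(p(b)+z_b^2-2z_a^2-2z_c^2\big)=-12z_b\,m(b),
\end{align*}
where
$$m(b):=z_b^2+\frac{p(b)}3-\frac23\big(z_a^2+z_b^2+z_c^2\big).$$
The last term of $m$ is the same at all three vertices, so $m$ satisfies (\ref{gauge}). The function $m$ is periodic and Lipschitz, and $m\beta=-12z_bm^2\le0$. Corollary \ref{ckey} and (\ref{sign2}) give $E\equiv0$.
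\end{proof}

\begin{proposition}\label{ppencil}
The dual billiard is of pencil type, and $G_+=G_-$ on all of $M$.
\end{proposition}

\begin{proof}
Consider
$$N(a,b)=D^2G_+=(\pa_2D)^2+\frac{p(b)}3D^2.$$
For fixed $b$ this is a quadratic form in $e(a)$. So $N(a,b)=n(b)\cdot\gamma(a)$ for some vector function $n$. We have $N(b,a)=D^2G_-$, so Proposition \ref{pint} says that $N$ is symmetric near the diagonal. By Lemma \ref{lsym}, $N$ is a symmetric biquadratic form in $e(a),e(b)$ with constant coefficients. In particular, $G_+=G_-$ everywhere.

Substituting the product $e_1e_2$ into a quadratic form on $\rr^3$ gives a symmetric biquadratic form in $e_1,e_2$. This is an injective linear map between two spaces of dimension six, hence an isomorphism. So there are quadratic forms $q_0,q_1$ with
$$D^2=q_0(e(a)e(b)),\qquad N=q_1(e(a)e(b)),$$
and $\gamma=\{q_0=0\}$. On each line $L_b$ we have $q_1/q_0=y^2/4+p(b)/3$. This function is non-constant and invariant under the involution $y\mapsto-y$. Thus the involutions are those defined by the pencil spanned by $q_0$ and $q_1$. The pencil has no real base points, since $N(a,a)=1$.
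\end{proof}

\subsection{Invariant curves. End of the proof}

Let $\Gamma$ now be any invariant curve, with functions $f$ and $V$. The restriction of $q_1/q_0$ to $\Gamma$ is the continuous $f$-invariant function $h=V^2/4+p/3$. We have to show that it is constant.

Suppose it is not. A circle homeomorphism with irrational rotation number has no non-constant continuous invariant functions. So the rotation number of $f$ is a fraction $r/n$. Every orbit converges to a periodic one, and hence every value of $h$ is attained on a periodic orbit.

Since $V>0$, we have $\max h>\max p/3$. So $h$ takes two values $\la_1<\la_2$ greater than $\max p/3$. The map $\pi_+\circ\pi_-^{-1}$ preserves $G$ and $dx\,dv$. It therefore preserves each of the closed curves
$$v=2\sqrt{\la_i-p(x)/3},\qquad i=1,2,$$
because each is a component of a level set of $G$ that contains a periodic orbit. On these curves it preserves the measure $dx/v$, so it is conjugate to rotations. The corresponding lifts $g_1,g_2$ have rotation number $r/n$. Hence $g_1^n=g_2^n=\id+r$. But $g_1>g_2$ by (\ref{twist}), a contradiction.

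Thus $\Gamma$ lies in a conic of the pencil. Being a convex curve, it is not contained in two lines, so it coincides with that conic. Cases (a) and (c) of Theorem \ref{twide} are proved.

\section{The Poncelet property. Proof of Theorem \ref{twide} in case (b)}

\subsection{Analytic families of circle maps}

\begin{proposition}\label{plin}
Let $f_t$ be lifts of circle diffeomorphisms, real analytic in $(x,t)$, where $t$ ranges over an open interval and $\pa_tf_t>0$. Suppose that the rotation number $\alpha(t)$ takes each rational value at most once. Then there is a positive real analytic function $\rho(x,t)$, periodic in $x$, such that $f_t$ preserves $\rho(x,t)\,dx$.
\end{proposition}

We use the Herman--Yoccoz theorem \cite{yoc}: an analytic circle diffeomorphism with Diophantine rotation number is analytically conjugate to a rotation. Claim 1 below follows an argument of Tsujii \cite{tsu}. The tori in Claim 2 are those of Arnold's construction of complex rotation numbers; see \cite{bg}.

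\begin{proof}
As at the end of the proof of Lemma \ref{ltri}, the equality $\alpha(t)=r/n$ implies $f_t^n=\id+r$. For irrational $\alpha(t)$ the map $f_t$ has a unique invariant probability measure $\nu_t$. The function $\rho$ will be its density, so it is enough to construct $\rho$ locally in $t$. We work inside a compact interval of parameters. The letters $c,C$ denote positive constants.

\medskip
\textbf{Claim 1.} \emph{The number $\alpha(t)$ is Diophantine for almost every $t$.}

Let $\alpha=\alpha(t)$ be irrational, let $r/n$ be a convergent of $\alpha$ with large $n$, and let $\alpha(t')=r/n$. We show that
\begin{equation}\label{tsu}
|t'-t|\le C|\alpha-r/n|.
\end{equation}
Assume that $r/n>\alpha$; the other case is symmetric. Fix $x$ and put
$$I_j=f_t^j\big([x,f_t^{-n}(x)+r]\big).$$
Since $r/n$ is a convergent, $I_1,\dots,I_n$ have disjoint interiors on the circle. So $f_t^{n-j}$ has uniformly bounded distortion on $I_j$.

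The points $x_j=f_t^{n-j}f_{t'}^j(x)$, $0\le j\le n$, increase from one end of $I_n$ to the other. The $f_t^{n-j}$-preimage of $[x_{j-1},x_j]$ lies in $I_j$ and has length at least $c(t'-t)$. Therefore $x_j-x_{j-1}\ge c(t'-t)|I_n|/|I_j|$. Summing and using the Cauchy--Schwarz inequality, we get
$$t'-t\le\frac C{n^2}\sum_{j=1}^n|I_j|.$$
The $\nu_t$-average of each $|I_j|$ over $x$ equals $r-n\alpha$. This proves (\ref{tsu}).

Each fraction $r/n$ corresponds to a single $t'$. By (\ref{tsu}) and the Borel--Cantelli lemma, for almost every $t$ only finitely many convergents satisfy $|\alpha(t)-r/n|<n^{-3}$. Claim 1 follows.

\medskip
For complex $t$ with small $\im t>0$, the curve $f_t(\rr)$ is a graph lying above $\rr$, at height comparable to $\im t$. Take the strip between these two curves modulo $\zz$, and glue its sides by $f_t$. This gives a holomorphic family of complex tori. Let $\rho_t(x)\,dx$ be the holomorphic differential on the torus with $\int_0^1\rho_t\,dx=1$, and let $\tau(t)=\int_0^{f_t(0)}\rho_t\,dx$ be its second period. Both depend holomorphically on $t$.

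The area of the torus in the metric $|\rho_t\,dx|$ is $\im\tau>0$. By invariance, $\rho_t$ extends to the region between $f_t^{-1}(\rr)$ and $f_t(\rr)$. Modulo $\zz$ this region covers the torus twice, and it contains the strip $|\im x|<c\im t$. The mean value inequality gives
\begin{equation}\label{L2}
\int_0^1|\rho_t|^2\,dx\le C\,\frac{\im\tau(t)}{\im t}.
\end{equation}

\textbf{Claim 2.} \emph{The right-hand side of (\ref{L2}) is locally bounded near the real axis.}

Let $\alpha=\alpha(t_0)$ be Diophantine. In the analytic coordinate that linearizes $f_{t_0}$, the map $f_{t_0+i\var}$ becomes
$$g(x)=x+\alpha+i\var u(x)+O(\var^2),\qquad u>0,$$
with the error estimated in $C^1$. The map $x+i\var\theta\mapsto(1-\theta)x+\theta g(x-\alpha)$, $0\le\theta\le1$, is quasiconformal, with dilatation bounded as $\var\to0$. It identifies the marked torus $\cc/(\zz+(\alpha+i\var)\zz)$ with ours. So $\tau(t_0+i\var)$ stays at a bounded hyperbolic distance from $\alpha+i\var$, and it tends to $\alpha$.

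Take a small rectangle in the upper half-plane whose base is a real interval with two such endpoints $t_0$. By Claim 1, the boundary values of $\tau$ on this rectangle are essentially bounded, and they are real almost everywhere on the base. Transfer $\tau$ conformally to the disk. A function with positive imaginary part belongs to the Hardy class $H^{1/2}$, so Smirnov's theorem shows that $\tau$ is bounded. It therefore extends across the base by reflection. This proves Claim 2.

\medskip
For a real trigonometric polynomial $\psi$ set $c_\psi(t)=\int_0^1\psi\rho_t\,dx$. By Claim 2, $|c_\psi|\le C\|\psi\|_{L^2}$. Invariance of the differential and Cauchy's theorem give
$$\int_0^1(\psi\circ f_t-\psi)\rho_t\,dx=0.$$
Let $t$ tend to a real $t_0$ with irrational $\alpha(t_0)$. Every weak $L^2$ limit of $\rho_t$ defines an $f_{t_0}$-invariant complex measure of total mass one. By unique ergodicity, this measure is $\nu_{t_0}$. So $c_\psi$ has real boundary values outside a countable set. It extends across the real axis by reflection, with the same bound.

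For almost every real $t$ the density of $\nu_t$ is analytic. Hence, on a compact set of parameters of positive length, $|c_\psi(t)|\le Ce^{-cj}$ for $\psi=\cos2\pi jx$ and $\psi=\sin2\pi jx$, uniformly in $j$. The two-constants theorem spreads this estimate, with a smaller $c$, to a complex neighborhood of the real interval. Summing the Fourier series gives a real analytic function $\rho(x,t)$. It is an invariant probability density for irrational $\alpha(t)$, and by continuity for all real $t$.

It remains to show that $\rho>0$. For fixed $t$, its zeros form a finite invariant subset of the circle. This set is empty if $\alpha(t)$ is irrational. If $\alpha(t_0)=r/n$, differentiate the identity $\int_x^{f_t^n(x)}\rho(\cdot,t)=n\alpha(t)$ at $t_0$. Since $f_{t_0}^n=\id+r$, we find that $\rho\,\pa_tf_t^n$ is independent of $x$ at $t=t_0$. The second factor is positive and $\rho$ has integral one, so $\rho$ has no zeros.
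\end{proof}

\subsection{Construction of the area form}

Assume (b), and parametrize $\gamma$ analytically. Let $F$ be the analytic function defining the foliation, normalized to vanish on $\gamma$ and to be positive on the other leaves. On each tangent line it has a zero of order exactly two at the tangency point. Hence, as a function of $(a,b)$, it equals $\delta^2F_0$, where $F_0$ is positive and analytic, and symmetric near the diagonal.

Use $t=\delta\sqrt{F_0}$ as the parameter of the leaves. The leaves are transversal to the coordinate lines, so $\pa_1t<0<\pa_2t$, also on the diagonal. Thus $f_t$ is an analytic family of diffeomorphisms with $\pa_tf_t>0$. It extends across $t=0$, with $f_0=\id$ and $f_{-t}=f_t^{-1}$.

By the Poncelet property, $f_t^n=\id+r$ whenever the rotation number is $r/n$. By strict monotonicity, this happens for at most one $t$. So Proposition \ref{plin} applies. The measure $t\rho(a,t)\,da\,dt$ is $T$-invariant and has the form (\ref{area}). By Theorem \ref{tconic}, $\gamma$ is a conic, and we are in case (c). Theorem \ref{twide} is proved.

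\section{Complete foliations. Proof of Theorem \ref{tcomplete} and Corollary \ref{cclass}}

\subsection{Reflection laws defined by a quadratic form}

\begin{lemma}\label{lq}
Let a real quadratic form $q$ have no zeros on the foliated annulus, $\gamma$ included. Suppose that $s=(y_1+y_2)/2$ at every $x$, where $y_1,y_2$ are the complex roots of the polynomial $y\mapsto q(\gamma'(x)-y\gamma(x))$. Then the dual billiard is $C^2$-smooth and satisfies assumption (a).
\end{lemma}

\begin{proof}
By Vieta's formula, $s=\frac12(\log|q(\gamma)|)'$, which is $C^2$. The expression $|\det(Z,dZ,dZ)|/|q(Z)|^{3/2}$ defines a smooth positive area density on $\rp^2\setminus\{q=0\}$. By (\ref{jac}), in the coordinates $(x,y)$ it equals
$$w(x)\,|q(\gamma'-y\gamma)|^{-3/2}\,dx\,dy.$$
This is invariant under $y\mapsto2s(x)-y$, and hence under $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cclass}]
For an outer billiard, apply the lemma to the square of the equation of the line at infinity. For an inner billiard, use the projective model of the surface. The reflection interchanges the two isotropic lines through each boundary point. The isotropic lines are the complex zeros of a real quadratic form $q$ on the dual plane, and no real zero of $q$ is a line that meets the closed table. So the lemma applies to the dual billiard. In both cases Theorem \ref{twide}(a) finishes the proof.
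\end{proof}

\subsection{Proof of Theorem \ref{tcomplete}}

Let $\mcc$ be the union of the increasing cones $\mcc_t$. It is an open convex cone that does not contain the origin. Let $\mcc^*$ be the cone of linear forms that are non-negative on $\mcc$. It is closed, convex and non-zero, and it contains no line.

An interior point of $\mcc^*$ defines a projective line that misses all the leaves. By completeness, $\mcc^*$ has empty interior. So it is a ray or a planar angle smaller than $\pi$. Let $\phi_1,\phi_2$ be its generators, equal in the case of a ray. Then
$$\mcc=\{\phi_1>0,\ \phi_2>0\}.$$

Put $y_i(x)=\phi_i(\gamma'(x))/\phi_i(\gamma(x))$. The vector $\gamma'-y\gamma$ lies in $\mcc$ exactly when $y<\min y_i$, and its opposite lies in $\mcc$ exactly when $y>\max y_i$. Comparing with (\ref{cone}) for the cones $\mcc_t$, we see that as $t\to1$,
$$s-V_t\to\min(y_1,y_2),\qquad s+V_t\to\max(y_1,y_2).$$
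Therefore $s=(y_1+y_2)/2$. Lemma \ref{lq} with $q=\phi_1\phi_2$ shows that the dual billiard is $C^2$-smooth and satisfies (a).

It remains to check that the foliation is wide. The functions $V_t$ decrease to the continuous function $V_*=|y_1-y_2|/2$. By Dini's theorem, the $f_t$ converge uniformly to the continuous map $f_*$ defined by $v_-(x,f_*(x))=V_*(x)$.

Take a point of $\rp^2$ at which both $\phi_1$ and $\phi_2$ vanish. It lies outside $\gamma$, so it equals $L_a\cap L_b$ for some $a<b<a+1$. On each of these two lines its coordinate is $y=y_1=y_2=s$. Hence
$$V_*(a)=V_*(b)=0,\qquad v_-(a,b)=v_-(b,a+1)=0.$$
This means that $f_*(a)=b$ and $f_*(b)=a+1$. Consequently $f_t^{12}(a)\to a+6$ as $t\to1$. For $t$ close to $1$ we get $f_t^{12}(a)>a+5$, so the rotation number of $\Gamma_t$ is at least $5/12>1/3$.

Theorem \ref{twide}(a) now shows that $\gamma$ and all the other leaves are conics of one pencil. Theorem \ref{tcomplete} is proved.

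\end{document}
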